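\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\title{Invertibility of sparse random matrices supported on a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the singularity probability of random matrices whose randomness is confined to the edges of a prescribed graph. Let $H$ be a $D$-regular graph on $n$ vertices whose non-trivial eigenvalues are at most $cD$ in absolute value, and retain each edge with probability $p\le 1/2$. We prove that the adjacency matrix of the resulting graph is singular with probability at most $\exp(-cpD)$ whenever $pD\ge C\log n$. Both the range and the exponent are optimal up to constants. The result extends to random signings and to arbitrary symmetric integer shifts. For the complete graph it gives a short proof of the exponential bound of Campos, Jenssen, Michelen and Sahasrabudhe. For matrices with independent entries we need no assumption on the graph: invertibility sets in within a single logarithmic factor of the fractional expectation threshold for perfect matchings.
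\end{abstract}
\maketitle

\section{Introduction}

This paper studies how the invertibility of a discrete random matrix depends on the positions of its random entries.

For a random $n\times n$ matrix $A=(a_{ij})$, put
\[
p_{ij}:=1-\sup_z\P(a_{ij}=z).
\]
The \emph{profile} $(p_{ij})$ records how much randomness each entry carries. It does not change when a deterministic matrix is added to $A$. We view it as a weighted graph, which is bipartite when the entries are independent and is a graph on $[n]:=\{1,\dots,n\}$ when $A$ is symmetric.

Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that a matrix of independent signs is singular with exponentially small probability. Bourgain, Vu and Wood \cite{BVW} extended this to all profiles that are bounded below. Basak and Rudelson \cite{BR} treated sparse matrices with i.i.d.\ entries. They obtained the bound $\exp(-cnp)$ for $p\ge C\log n/n$, together with estimates on the smallest singular value. For Bernoulli entries, sharper forms appear in \cite{BR2,LT}.

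Symmetric matrices are harder, because the determinant is quadratic in each row. Costello, Tao and Vu \cite{CTV} showed that symmetric sign matrices are asymptotically almost surely invertible. Counting arguments over finite fields \cite{FJ,CMMM} led to the bound $\exp(-c\sqrt n)$. The exponential bound is due to Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}. See \cite{LYY} for general profiles bounded below, \cite{OAI} for the sharp exponential rate, and \cite{CV,Wei,BR2} for sparse Erd\H os--R\'enyi graphs.

In all of these results the underlying graph is complete. Less is known when it is a prescribed sparse graph, a gap noted in the survey \cite{Tik}. The closest results concern independent entries. Rudelson and Zeitouni \cite{RZ} and Cook \cite{Cook2} treat broadly connected profiles. Cook \cite{Cook1} treats random signs on patterns with strong expansion, obtaining the bound $O(d^{-1/4})$ for random $d$-regular patterns with $d\ge C\log^2n$. An exponential bound for dense random regular patterns was proved recently in \cite{LSYY}.

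Our first result covers symmetric matrices supported on an arbitrary spectral expander. Below, $\mathbf 1$ is the vector of ones and $\|\cdot\|$ is the operator norm.

\begin{thm}\label{thm:sym}
There are absolute constants $c,C>0$ with the following property. Let $n\ge2$, and let $A$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent. Suppose that each entry takes integer values in a deterministic interval of length $n$. Let $W$ be a symmetric matrix with zero diagonal and $0\le w_{ij}\le p_{ij}$, all of whose row sums equal $d$. If
\[
\Big\|W-\frac dn\mathbf 1\mathbf 1^{\mathsf T}\Big\|\le cd\qquad\text{and}\qquad d\ge C\log n,
\]
then $\P(\det A=0)\le \exp(-cd)$.
\end{thm}

Write $H_p$ for the subgraph of $H$ in which each edge is kept independently with probability $p$. Taking $W$ to be a multiple of the adjacency matrix $\mathrm{Adj}(H)$ gives the following.

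\begin{cor}\label{cor:sym}
Let $H$ be a $D$-regular graph on $n$ vertices. Suppose that all its eigenvalues except the largest have absolute value at most $cD$. Let $M$ be any symmetric integer matrix.
\begin{enumerate}
\item[(i)] If $d:=D\min(p,1-p)\ge C\log n$, then $M+\mathrm{Adj}(H_p)$ is singular with probability at most $\exp(-cd)$.
\item[(ii)] If $D\ge 2C\log n$ and $A$ is the adjacency matrix of a uniformly random signing of $H$, then $M+A$ is singular with probability at most $\exp(-cD/2)$.
\end{enumerate}
\end{cor}

\begin{rmk}
Part (i) is optimal up to constants for $p\le1/2$. A given vertex of $H_p$ is isolated with probability $(1-p)^D\ge4^{-pD}$. If $pD\le\frac12\log n$, a second moment computation shows that isolated vertices exist with probability tending to one. Part (ii) for the complete graph, after conditioning on the diagonal, is the theorem of \cite{CJMS}. Our proof does not use that theorem.
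\end{rmk}

For independent entries, expansion can be replaced by a condition on perfect matchings. We identify a permutation $\sigma$ with the set $\{(i,\sigma(i)):i\in[n]\}$.

\begin{thm}\label{thm:ind}
There are absolute constants $c,C>0$ with the following property. Let $n\ge2$, and let $A$ be an $n\times n$ matrix with independent complex entries. Suppose that $d\ge C\log n$ and that some probability measure $\nu$ on permutations satisfies
\begin{equation}\label{eq:spread}
\nu(\sigma\supset S)\le\prod_{(i,j)\in S}\frac{p_{ij}}{d}\qquad\text{for every }S\subset[n]^2.
\end{equation}
Then $\P(\det A=0)\le\exp(-cd)$.
\end{thm}

Condition \eqref{eq:spread} is the spread condition under which the fractional Kahn--Kalai theorem \cite{FKNP} produces a perfect matching. Theorem \ref{thm:ind} produces a non-zero determinant under the same hypothesis. The uniform measure satisfies \eqref{eq:spread} with $d=np/e$ when all $p_{ij}\ge p$. This recovers the singularity bound of \cite{BR} without moment assumptions, and shows that the logarithm is needed.

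\begin{cor}\label{cor:ind}
Let $H$ be any bipartite graph with $n$ vertices on each side, and suppose that $H_{p_0}$ has a perfect matching with probability at least $1/2$. If $2Cp_0\log n\le p\le1/2$, then the biadjacency matrix of $H_p$ is singular with probability at most $\exp(-cp/(2p_0))$.
\end{cor}

To see this, let $\nu$ be the law of a perfect matching of $H_{p_0}$, chosen by a fixed rule and conditioned to exist. Then $\nu(\sigma\supset S)\le(2p_0)^{|S|}$. Since a graph without a perfect matching has a singular biadjacency matrix, the two thresholds differ by a factor $O(\log n)$ in every bipartite graph.

\begin{rmk}
Unlike \cite{BR}, we bound only the singularity probability and not the smallest singular value. We do not know whether Theorem \ref{thm:sym} holds under a condition like \eqref{eq:spread}, or for non-integer entries. We also do not know whether the logarithm in Corollary \ref{cor:ind} can be replaced by a constant when $H_{p_0}$ has a perfect matching with probability at least $1-n^{-C}$.
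\end{rmk}

\subsection*{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects the tools and describes the proof of Theorem \ref{thm:sym}.
\item Sections \ref{sec:small} and \ref{sec:large} bound the expected number of solutions of a symmetric random system modulo an exponentially large prime. They treat solutions of small and large support respectively.
\item Section \ref{sec:symproof} deduces Theorem \ref{thm:sym}.
\item Section \ref{sec:indproof} proves Theorem \ref{thm:ind}. It does not depend on Sections \ref{sec:small}--\ref{sec:symproof}.
\end{itemize}

\section{Preliminaries and Proof Outline}\label{sec:prelim}

For $0<\tau\le1$, let $\xi^\tau=(\xi_j^\tau)$ have independent coordinates, each distributed as a rate one continuous time simple random walk on $\Z$ at time $\tau$. Let $q$ be an odd prime, and put $\Psi(x):=1-\cos(2\pi x/q)$ for $x\in\F_q$. For a family $x=(x_j)$ of elements of $\F_q^k$, Fourier inversion gives
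\begin{equation}\label{eq:rho}
\rho_\tau(x):=\P\Big(\sum_j\xi^\tau_jx_j=0\Big)=q^{-k}\sum_{\alpha\in\F_q^k}\exp\Big(-\tau\sum_j\Psi(\alpha\cdot x_j)\Big).
\end{equation}
It follows that $\rho_\tau(x)\ge q^{-k}$ and that $0$ is the most likely value of the sum. Moreover, $\rho_\tau(x)$ can only increase when $\tau$ decreases or some $x_j$ are deleted.

Each $\xi^\tau_j$ takes each of the values $\pm1$ with probability at least $\tau/6$. Conditioning on all but $k$ suitable coordinates, as in Odlyzko's lemma \cite{Odl}, gives
\begin{equation}\label{eq:odl}
\P(\xi^\tau\in U)\le e^{-\tau k/6}\qquad\text{for every subspace $U\subset\F_q^h$ of codimension $k$.}
\end{equation}
Since $\sqrt{\Psi(x)}=\sqrt2\,|\sin(\pi x/q)|$, Minkowski's inequality shows that
\begin{equation}\label{eq:subadd}
y\mapsto\Big(\sum_j\Psi(y_j)\Big)^{1/2}\quad\text{is subadditive.}
\end{equation}

We will use Finner's inequality \cite{Fin}. Suppose that each element of a finite set $S$ lies in exactly $h$ of the sets $P_i\subset S$. Then, for a finite set $G$ and functions $f_i\ge0$,
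\begin{equation}\label{eq:finner}
\sum_{x\in G^S}\prod_if_i(x|_{P_i})\le\prod_i\Big(\sum_{y\in G^{P_i}}f_i(y)^h\Big)^{1/h}.
\end{equation}

We now fix the setting of Sections \ref{sec:small} and \ref{sec:large}. Put
\[
\delta:=10^{-6},\qquad\eta:=\delta^2/1000,\qquad h:=\lfloor d/8\rfloor.
\]
We assume $C\log n\le d\le n$ and $n<q\le e^{c_0d}$, where $c_0$ is a sufficiently small absolute constant and $C$ is sufficiently large. In particular $d$ is large, $h\ge d/9$ and $q\ge32$.

Let $H$ be a graph on $[n]$, and let $e(S,T)$ count the ordered adjacent pairs in $S\times T$. We assume that
\begin{equation}\label{eq:H1}
\text{all degrees of $H$ lie in }[0.9d,1.1d],
\end{equation}
\begin{equation}\label{eq:H2}
\Big|e(S,T)-\frac{d|S||T|}{n}\Big|\le\eta d\max(|S|,|T|)\qquad\text{for all }S,T\subset[n].
\end{equation}
Each edge carries a coefficient $b_{ij}=b_{ji}\in\F_q\setminus\{0\}$. Let $V$ be $[n]$ with one vertex removed. For a spanning subgraph $\Gamma$ of $H[V]$ and $u,v\in\F_q^V$, define
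\[
\omega_\Gamma(u,v):=\exp\Big(-\frac14\sum_{\{i,j\}\in\Gamma}\Psi\big(b_{ij}(u_iv_j+u_jv_i)\big)\Big),\qquad
P_\Gamma(v):=q^{-|V|}\sum_u\omega_\Gamma(u,v).
\]
By Fourier inversion, $P_\Gamma(v)$ is the probability that $v$ is annihilated by the symmetric matrix with independent entries $b_{ij}\xi^{1/4}_{ij}$ on the edges of $\Gamma$ and zeros elsewhere. The weight $\omega_\Gamma$ is symmetric in $u$ and $v$, and it increases when edges are deleted.

The proof of Theorem \ref{thm:sym} runs as follows. The decoupling of \cite{CTV} reduces it to an estimate on $\sum_vP_{H[V]}(v)$. Working modulo a prime follows \cite{FJ,CMMM}, but here the prime is as large as $e^{c_0d}$. For $v$ of large support we keep only the edges across a bipartition, a use of Fourier positivity that comes from \cite{CJMS}. We then sum over $u$ and $v$ jointly, and there are two cases.

If $u_iv_j+u_jv_i$ vanishes on almost all edges, a linear substitution makes the support of $u$ small. This returns us to the small support estimate with $u$ and $v$ exchanged. Otherwise, slowing down the walks increases the contribution by a factor $K^n$, with $K$ as large as we wish. This comparison goes back to \cite{Hal,KKS}. On the other hand, the entire sum is at most $q\cdot48^n$ at any fixed speed, provided $c_0$ is small enough. Hence the second case is negligible.

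\section{Vectors with a small support}\label{sec:small}

\begin{prop}\label{p:small}
If $\Gamma$ has minimum degree at least $d/3$, then
\[
\sum_{0<|\supp v|\le\delta n}P_\Gamma(v)\le e^{-d/500}.
\]
\end{prop}

We first distribute the coordinates in a given support among independent equations.

\begin{lem}\label{l:peel}
Let $S\subset V$ and $0<|S|\le\delta n$. There are an ordering of $V$ and sets $P_i\subset S$, $i\in V$, with the following properties. The set $P_i$ consists of at most $h/2$ neighbors of $i$ in $\Gamma$, all preceding $i$. Each $j\in S$ belongs to exactly $2h$ of the sets $P_i$.
\end{lem}

\begin{proof}
Let $S'\subset S$ be non-empty, and let $U$ be the set of vertices with more than $h/2\ge d/18$ neighbors in $S'$. Then $|U|<|S'|$, since a subset of $U$ of size $|S'|$ would violate \eqref{eq:H2}. Therefore
\[
e(S',S'\cup U)\le2(\delta+\eta)d|S'|\le d|S'|/12.
\]
So some $j\in S'$ has at least $d/3-d/12\ge2h$ neighbors in $\Gamma$ outside $S'\cup U$. Put $j$ into $P_i$ for exactly $2h$ of these neighbors $i$, and remove $j$ from $S'$.

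Start from $S'=S$ and repeat until $S'$ is empty. Order $S$ in the reverse order of removal, and place $V\setminus S$ after it. Then the elements of $P_i$ precede $i$. When $P_i$ receives its first element, $i$ has at most $h/2$ neighbors in the current set $S'$. All elements of $P_i$ come from that set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
Write $\rho=\rho_{1/4}$. Let $s\le h/2$, and consider an $h\times s$ matrix over $\F_q$ with independent entries distributed as $\xi^{1/4}_j$. By \eqref{eq:odl}, each column lies in the span of the preceding ones with conditional probability at most $e^{-h/48}$. Computing the expected size of the kernel gives
\[
\sum_{x\in\F_q^s}\rho(x)^h\le(1+qe^{-h/48})^s\le2.
\]
The term $x=0$ contributes $1$, and $\rho(x)\le e^{-1/24}$ for $x\ne0$. Hence
\begin{equation}\label{eq:tall}
\Big(\sum_{x\in\F_q^s\setminus\{0\}}\rho(x)^{2h}\Big)^{1/(2h)}\le e^{-1/48}.
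\end{equation}

Fix one outcome of Lemma \ref{l:peel} for each $S$. Let $m=m(S)\ge2h$ be the number of non-empty sets $P_i$. Go through the vertices from last to first, revealing at vertex $i$ the entries that join it to earlier vertices. This determines the $i$-th equation. Thus
\[
P_\Gamma(v)\le\prod_{i:P_i\ne\emptyset}\rho\big((b_{ij}v_j)_{j\in P_i}\big).
\]
Apply \eqref{eq:finner} with $G=\F_q\setminus\{0\}$ and exponent $2h$. By \eqref{eq:tall},
\begin{equation}\label{eq:oneS}
\sum_{\supp v=S}P_\Gamma(v)\le e^{-m/48}.
\end{equation}

We claim that at most $e^{m/100}$ sets $S$ have $m(S)=m$. If $m>n/200$, this follows from $\sum_{s\le\delta n}\binom ns\le e^{n/20000}$. For $m\le n/200$ we use a container argument in the style of \cite{Sap}.

Put $T_j:=\{i:j\in P_i\}$. Go through $S$, adding $j$ to a set $S_0$ whenever at least $h$ elements of $T_j$ are not yet covered by the sets $T_{j'}$, $j'\in S_0$. Then $|S_0|\le m/h$. The neighborhood $Y$ of $S_0$ in $H$ has size at most $10m\le n/20$. Every element of $S$ lies in the set $S^*$ of vertices with at least $h$ neighbors in $Y$. By \eqref{eq:H2},
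\[
\frac d9|S^*|\le\frac d{20}|S^*|+\eta d\max(|S^*|,10m),
\]
so $|S^*|\le170\eta m$. Since $S_0$ determines $S^*$, the number of sets $S$ is at most $(n+1)^{m/h}2^{170\eta m}\le e^{m/100}$. This proves the claim.

Summing \eqref{eq:oneS} over $S$ gives at most $\sum_{m\ge2h}e^{-m/93}\le e^{-d/500}$.
\end{proof}

\section{Vectors with a large support}\label{sec:large}

The next proposition says that, up to a factor $2q$, solutions with a large support are no more concentrated than a uniformly random vector.

\begin{prop}\label{p:large}
For every function $f:\F_q^V\to[0,1]$,
\[
\sum_{|\supp v|>\delta n}P_{H[V]}(v)f(v)\le2q\Big(q^{-|V|}\sum_{v}f(v)+e^{-d/500}+e^{-n}\Big).
\]
\end{prop}

\subsection{A moment bound for dense matrices}
We begin with a comparison whose strength grows with the codimension. Over $\mathbb Q$, an inequality of this kind was proved in \cite{HKSS} and used there to bound the corank. The two lemmas below adapt that strategy to $\F_q$.

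\begin{lem}\label{l:codim}
Let $U\subset\F_q^h$ have codimension $k$, and put $\pi_\tau:=\P(\xi^\tau\in U)$. If $\pi_\tau\ge q^{-2}/2$, then $\pi_\tau\le6e^{-\tau k/800}\pi_{\tau/4}$.
\end{lem}

\begin{proof}
For $y\ge0$ let $T_y:=\{\theta\in U^\perp:\sum_j\Psi(\theta_j)\le y\}$ and $\mu(y):=q^{-k}|T_y|$. Then
\[
\pi_\tau=\int_0^\infty\mu(y)\,\tau e^{-\tau y}\,dy,
\]
and $\pi_\tau$ is non-increasing in $\tau$. We may therefore assume $k\ge12$. We claim that
\begin{equation}\label{eq:doubling}
\mu(y)\le q^{-3}+e^{-k/5}\mu(4y)\qquad\text{for }y\le y_0:=k/400.
\end{equation}

To prove it, suppose that $|T_y|\ge q^{k-3}$. Choose $k$ coordinates that determine the elements of $U^\perp$, and lift them to $(-q/2,q/2)$. This identifies $T_y$ with a set $T\subset\Z^k$.

Compress $T$ as in \cite{BL,GT}: repeatedly replace all fibers parallel to a coordinate axis by initial segments of $\Z_{\ge0}$ of the same size. Since $|X+X'|\ge|X|+|X'|-1$ for non-empty $X,X'\subset\Z$, this does not increase $|T+T|$. We end with a down-set $T'\subset\{0,\dots,q-1\}^k$ of size $|T|$. The points $2z-\epsilon$ with $z\in T'$ and $\epsilon\in\{0,1\}^{\supp z}$ are distinct elements of $T'+T'$. At most $2^kq^{k/2}\le|T|/2$ points $z$ have $|\supp z|<k/2$. Hence
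\[
|T+T|\ge2^{k/2-1}|T|.
\]

By \eqref{eq:subadd}, reduction modulo $q$ maps $T+T$ into $T_{4y}$. Since $\Psi(x)\ge8x^2/q^2$ for $|x|\le q/2$, each point of $T$ has squared norm at most $q^2y_0/8$. So two points of $T+T$ with the same reduction differ by $qz$, where $z\in\Z^k$ and $\|z\|_2^2\le2y_0$. The number of such $z$ is at most
\[
e^{10y_0}\Big(\sum_{m\in\Z}e^{-5m^2}\Big)^k\le e^{k/20}.
\]
Thus $|T_{4y}|\ge2^{k/2-1}e^{-k/20}|T_y|\ge e^{k/5}|T_y|$, which proves \eqref{eq:doubling}.

Splitting the integral at $y_0$ now gives
\[
\pi_\tau\le q^{-3}+e^{-k/5}\pi_{\tau/4}+2e^{-\tau y_0/2}\pi_{\tau/2}\le\tfrac12\pi_\tau+3e^{-\tau k/800}\pi_{\tau/4}.\qedhere
\]
\end{proof}

\begin{lem}\label{l:dense}
If $q\le e^{\tau h/4800}$, then $\sum_{x\in(\F_q^2)^h}\rho_\tau(x)^h\le48^h$.
\end{lem}

\begin{proof}
Fix $x$ and let $L:=\{y\in\F_q^h:\sum_jy_jx_j=0\}$. Put $\rho:=\rho_\tau(x)$, $\rho':=\rho_{\tau/4}(x)$ and $m:=\lceil h/2\rceil$. Recall that $\rho'\ge\rho\ge q^{-2}$.

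We draw a random sequence of linearly independent vectors in $L$. Each of the first $m$ vectors is distributed as $\xi^{\tau/4}$, conditioned to lie in $L$ and outside the span of its predecessors. By \eqref{eq:odl}, that span has probability at most $e^{-\tau h/48}\le\rho'/2$. So the conditioning event has probability at least $\rho'/2$.

We continue in the same way with $\xi^\tau$, as long as the current span $U$ satisfies $\P(\xi^\tau\in U)<\rho/2$. In these steps the conditioning event has probability at least $\rho/2$. Suppose the process stops at a sequence $\mathbf y$ whose span $U\subset L$ has codimension $k$. Then Lemma \ref{l:codim} applies to $U$ and gives $\rho/\rho'\le12e^{-\tau k/800}$.

Let $\pi(\mathbf y)$ be the probability of $\mathbf y$ without any conditioning. It does not depend on $x$. The probability that the process outputs $\mathbf y$ is at most $\pi(\mathbf y)(2/\rho')^m(2/\rho)^{h-k-m}$. These probabilities sum to one, and multiplying by $\rho^h$ gives
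\[
\rho^h\le\sum_{k}\sum_{\mathbf y}\pi(\mathbf y)\,2^h\big(12e^{-\tau k/800}\big)^m.
\]
Here we may let the inner sum run over all linearly independent sequences of length $h-k$ in $L$. Each such sequence lies in $L$ for exactly $q^{2k}$ choices of $x$. Also $\sum_{\mathbf y}\pi(\mathbf y)\le1$ for each length. Therefore
\[
\sum_x\rho_\tau(x)^h\le24^h\sum_{k\ge0}\big(q^2e^{-\tau h/1600}\big)^k\le48^h.\qedhere
\]
\end{proof}

\subsection{Pairs that are far from orthogonal}
Let $V=V_1\cup V_2$ be a partition with $|V_1|-|V_2|\in\{0,1\}$, and let $\Gamma$ consist of the edges of $H$ between $V_1$ and $V_2$. Call the partition \emph{good} if $\Gamma$ has minimum degree at least $d/3$.

Given $u$ and $v$, set $\alpha_i:=(u_i,v_i)$ for $i\in V_1$ and $\beta_j:=(v_j,u_j)$ for $j\in V_2$. Then $u_iv_j+u_jv_i=\alpha_i\cdot\beta_j$. Call $i\in V_1$ \emph{exceptional} if $\alpha_i\cdot\beta_j\ne0$ for more than $\eta d$ of its neighbors $j$ in $\Gamma$. Call $(u,v)$ \emph{far} if at least $\eta n$ vertices are exceptional.

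\begin{lem}\label{l:far}
For a good partition, $q^{-|V|}\sum_{(u,v)\text{ far}}\omega_\Gamma(u,v)\le qe^{-n}$.
\end{lem}

\begin{proof}
Fix an integer $K$ with $96(2/K)^\eta\le e^{-1}$, and put $\tau:=1/(4K^2)$. Both are absolute constants, chosen before $c_0$.

\emph{Step 1: one row.} Fix $\beta=(\beta_j)$ and $i\in V_1$. With $j$ running over the neighbors of $i$ in $\Gamma$, let
\[
\psi_i(\alpha):=\sum_j\Psi(b_{ij}\,\alpha\cdot\beta_j),\qquad Z_i(\beta):=\sum_{\alpha\in\F_q^2}e^{-\tau\psi_i(\alpha)}\ge1.
\]
The values $\alpha_i$ that make $i$ exceptional form a union of sets $\ell\setminus\{0\}$, where $\ell$ is a line through the origin. On such a line the average of $\psi_i$ exceeds $\eta d$. So $T_y:=\{\alpha\in\ell:\psi_i(\alpha)\le y\}$ is a proper subset of $\ell$ when $y\le\eta d$.

By \eqref{eq:subadd}, $T_y$ contains the $K$-fold sumset of $T_{y/K^2}$. The Cauchy--Davenport theorem therefore gives $|T_{y/K^2}|-1\le(|T_y|-1)/K$ for $y\le\eta d$. Integrating against $\tau e^{-\tau y}dy$, we get
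\[
\sum_{\alpha\in\ell\setminus\{0\}}e^{-\psi_i(\alpha)/4}\le\frac1K\sum_{\alpha\in\ell\setminus\{0\}}e^{-\tau\psi_i(\alpha)}+qe^{-\tau\eta d}.
\]
There are at most $q+1$ lines, and $q(q+1)e^{-\tau\eta d}\le1/K$. Hence the sum of $e^{-\psi_i(\alpha)/4}$ over the exceptional values of $\alpha$ is at most $(2/K)Z_i(\beta)$. The sum over all values is at most $Z_i(\beta)$.

Summing over the possible sets of exceptional vertices and using \eqref{eq:rho}, we obtain
\begin{equation}\label{eq:far1}
q^{-|V|}\sum_{(u,v)\text{ far}}\omega_\Gamma(u,v)\le2^n\Big(\frac2K\Big)^{\eta n}q^{|V_1|-|V_2|}\sum_\beta\prod_{i\in V_1}\rho_\tau\big((b_{ij}\beta_j)_j\big).
\end{equation}

\emph{Step 2: a regular subgraph.} Delete one vertex of $V_1$ if necessary, so that both sides have $N:=|V_2|$ vertices. This can only increase the last sum in \eqref{eq:far1}. By the max-flow min-cut theorem, the remaining graph has an $h$-regular spanning subgraph provided that $e(I,J)\ge h(|I|+|J|-N)$ for all subsets $I,J$ of the two sides.

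By symmetry we may assume $|I|\le|J|$ and $|I|+|J|>N$, and it suffices to show $e(I,J)\ge h|I|$. If $|I|\le n/8$, note that the complement of $J$ in its side is smaller than $I$. So \eqref{eq:H2} gives
\[
e(I,J)\ge\big(d/3-1-d/8-\eta d\big)|I|\ge h|I|.
\]
If $|I|>n/8$, then $n/5\le|J|\le4|I|$, and \eqref{eq:H2} gives $e(I,J)\ge(1/5-4\eta)d|I|\ge h|I|$.

\emph{Step 3: reduction to dense blocks.} Keep only the edges of this regular subgraph, which again can only increase the sum. Apply \eqref{eq:finner} with $G=\F_q^2$, as in the reduction to complete bipartite graphs in \cite{Kahn}. The coefficients $b_{ij}$ can be scaled out of each factor. By Lemma \ref{l:dense}, the last sum in \eqref{eq:far1} is at most $48^N$. The choice of $K$ finishes the proof.
\end{proof}

\subsection{Pairs that are nearly orthogonal}
Say that the partition \emph{splits} $v$ if $v$ has at least $\delta n/3$ non-zero coordinates in each part.

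\begin{lem}\label{l:near}
Suppose that the partition splits $v$ and that $(u,v)$ is not far. Then for some $\lambda\in\F_q$ the vector $z$ given by
\[
z_i:=u_i+\lambda v_i\quad(i\in V_1),\qquad z_j:=u_j-\lambda v_j\quad(j\in V_2)
\]
satisfies $|\supp z|\le\delta n$. For every $\lambda$ we have $\omega_\Gamma(u,v)=\omega_\Gamma(z,v)$.
\end{lem}

\begin{proof}
The last assertion holds because $z_iv_j+z_jv_i=u_iv_j+u_jv_i$ on $\Gamma$.

For a set $\mathcal L$ of lines through the origin of $\F_q^2$, let $X(\mathcal L)$ be the set of $i\in V_1$ such that $\alpha_i$ is non-zero and orthogonal to a line of $\mathcal L$. Let $Y(\mathcal L)$ be the set of $j\in V_2$ such that $\beta_j$ is non-zero and lies on a line of $\mathcal L$. Put $s:=\delta n/10$. Each side has more than $3s$ non-zero vectors.

Since $(u,v)$ is not far, at most $2.1\eta dn$ edges of $\Gamma$ have $\alpha_i\cdot\beta_j\ne0$. Every edge between $X(\mathcal L)$ and $Y(\mathcal L^c)$ is of this kind. By \eqref{eq:H2}, two sets of size at least $s$ are joined by at least $(\delta^2/100-\eta)dn=9\eta dn$ edges. Hence
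\begin{equation}\label{eq:lines}
\min\big(|X(\mathcal L)|,|Y(\mathcal L^c)|\big)<s\qquad\text{for every }\mathcal L.
\end{equation}

Suppose that $|X(\{\ell\})|<s$ for every line $\ell$. Then some $\mathcal L$ has both $|X(\mathcal L)|\ge s$ and $|X(\mathcal L^c)|\ge s$. By \eqref{eq:lines}, fewer than $2s$ of the $\beta_j$ are non-zero, a contradiction.

So $|X(\{\ell\})|\ge s$ for some $\ell$. Applying \eqref{eq:lines} twice, we find that $\beta_j\in\ell$ for all but $s$ vertices $j\in V_2$, and then that $\alpha_i\perp\ell$ for all but $s$ vertices $i\in V_1$. As $v$ has more than $s$ non-zero coordinates in $V_2$, the line $\ell$ is spanned by a vector $(1,\lambda)$. For this $\lambda$, $|\supp z|\le2s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:large}]
Choose the partition uniformly at random. Fix $v$ with $|\supp v|>\delta n$. By \eqref{eq:H1} and Hoeffding's inequality for sampling without replacement, the partition is good and splits $v$ with probability at least $1/2$. Also $P_{H[V]}(v)\le P_\Gamma(v)$ for every partition. By averaging, the sum in the proposition is at most
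\[
2q^{-|V|}\sum_{v\text{ split}}\ \sum_u\omega_\Gamma(u,v)f(v)
\]
for some good partition.

By Lemma \ref{l:far}, the far pairs contribute at most $2qe^{-n}$. For the other pairs we use Lemma \ref{l:near}, noting that $\lambda$, $z$ and $v$ determine $u$. They contribute at most
\[
2q\sum_{|\supp z|\le\delta n}q^{-|V|}\sum_v\omega_\Gamma(z,v)f(v)\le2q\Big(q^{-|V|}\sum_vf(v)+\sum_{0<|\supp z|\le\delta n}P_\Gamma(z)\Big).
\]
Here we used $\omega_\Gamma(0,v)=1$ and the symmetry of $\omega_\Gamma$. Proposition \ref{p:small} bounds the last sum.
\end{proof}

\section{Proof of Theorem \ref{thm:sym}}\label{sec:symproof}

\emph{Step 1: reduction to a fixed graph.} Let $A'$ be an independent copy of $A$. Choosing each entry on or above the diagonal from the pair $(a_{ij},a'_{ij})$ by a fair coin does not change the law of the matrix. We have
\[
\P(a_{ij}\ne a'_{ij})=1-\sum_z\P(a_{ij}=z)^2\ge p_{ij}\ge w_{ij}.
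\]
By discarding pairs at random, we obtain a graph $H$ that contains each pair $\{i,j\}$ independently with probability $w_{ij}$, and such that $a_{ij}\ne a'_{ij}$ on its edges.

Take $c\le\eta/2$, and put $s:=\max(|S|,|T|)$. The spectral assumption gives
\[
\big|\E\,e(S,T)-d|S||T|/n\big|\le\eta ds/2.
\]
By Bernstein's inequality, \eqref{eq:H2} fails for $(S,T)$ with probability at most $2e^{-c'ds}$, for an absolute constant $c'>0$. There are at most $(n+1)^{2s}$ pairs with a given $s$. Together with Chernoff's bound for the degrees, this shows that \eqref{eq:H1} and \eqref{eq:H2} hold with probability at least $1-e^{-c''d}$.

Condition on such an $H$, on all the pairs, and on all coins except those on the edges of $H$. Now the entries on the edges of $H$ are independent, each uniform on two integers whose difference $b_{ij}$ satisfies $0<|b_{ij}|\le n$. All other entries are deterministic. Choose a prime $q\in[e^{c_0d}/2,e^{c_0d}]$. Then $q>n$, so $b_{ij}\ne0$ in $\F_q$.

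\emph{Step 2: decoupling.} Fix a vertex $t$ and put $V:=[n]\setminus\{t\}$. Let $B$ be the principal submatrix of $A$ on $V$, let $B^+$ be its pseudoinverse, and let $X$ be the $t$-th column of $A$ restricted to $V$. If $A$ has a null vector whose $t$-th coordinate is non-zero, then the event
\[
\mathcal E_t:=\{X\in\operatorname{Im}B,\ \ X^{\mathsf T}B^+X=a_{tt}\}
\]
occurs. Thus $\P(\det A=0)\le\sum_t\P(\mathcal E_t)$.

Split the neighbors of $t$ into two sets of size at least $d/3$. Write $X=X'+X''$, where $X'$ is the restriction of $X$ to the first set. Take independent copies $X'_0,X'_1,X'_2$ of $X'$ and $X''_0,X''_1$ of $X''$. By Jensen's inequality, with probability at least $\P(\mathcal E_t)^6$ all six vectors $X'_a+X''_b$ satisfy the conditions in $\mathcal E_t$ with the same $B$.

Put $Y_a:=X'_a-X'_0$ for $a=1,2$, and $Z:=X''_1-X''_0$. Taking differences of the six conditions gives $Z\in\operatorname{Im}B$ and $Y_a^{\mathsf T}B^+Z=0$. So the system
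\[
Bv=\kappa Z,\qquad Y_1\cdot v=Y_2\cdot v=0
\]
has a non-zero rational solution $(v,\kappa)$. Reduce a primitive integer solution modulo $q$ and rescale it. We find that either $Z=0$, or some non-zero $v\in\F_q^V$ satisfies $Bv\in\{0,Z\}$ and $Y_1\cdot v=Y_2\cdot v=0$.

The variables $B,Z,Y_1,Y_2$ are independent. With $f(v):=\P(Y_1\cdot v=Y_2\cdot v=0)$, and all equations taken in $\F_q$, it follows that
\begin{equation}\label{eq:dec}
\P(\mathcal E_t)^6\le2^{-d/3}+2\sum_{v\ne0}\max_w\P(Bv=w)\,f(v).
\end{equation}

\emph{Step 3: counting solutions.} Since $|\cos(\pi x/q)|\le e^{-\Psi(x)/4}$, Fourier inversion gives $\P(Bv=w)\le P_{H[V]}(v)$ for every $w$. Moreover,
\[
q^{-|V|}\sum_vf(v)\le q^{-2}+\P(Y_1,Y_2\text{ are linearly dependent})\le q^{-2}+3\cdot2^{-d/3}.
\]
Apply Proposition \ref{p:small} with $\Gamma=H[V]$, and Proposition \ref{p:large}. As $c_0$ is small, the right side of \eqref{eq:dec} is at most $5/q$. Therefore the original matrix satisfies
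\[
\P(\det A=0)\le e^{-c''d}+n(5/q)^{1/6}\le e^{-cd},
\]
provided $c$ is small and $C$ is large.\qed

\section{Proof of Theorem \ref{thm:ind}}\label{sec:indproof}

We first replace most entries by sparse Gaussian ones without decreasing the singularity probability. Hunter, Kwan and Sauermann \cite{HKS} also combine a relative anti-concentration inequality with linearity in each row, in a recursion for the permanent. Here the inequality takes the form of an exact mixture, which can be applied to all rows with no loss.

In this section, $\rho_\tau(x):=\P(\sum_j\xi_j^\tau x_j=0)$ for a complex vector $x$.

\begin{lem}\label{l:swap}
Let $x$ have $s$ non-zero coordinates, and let $\epsilon_j$ be independent and uniform on $\{0,1\}$. Then $\P(\sum_j\epsilon_jx_j=z)\le\rho_{1/4}(x)$ for every $z$. Moreover, for every positive integer $K$,
\[
\rho_{\tau}(x)\le\frac1K\,\rho_{\tau/K^2}(x)+\Big(1-\frac1K\Big)e^{-\tau s/K^2}.
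\]
\end{lem}

\begin{proof}
Identify the group generated by the $x_j$ with $\Z^m$. On the torus $\mathbb T^m$, put
\[
\psi(\theta):=\sum_j\big(1-\cos(2\pi\theta\cdot x_j)\big).
\]
Then $\rho_\tau(x)=\int e^{-\tau\psi}$, and the first assertion follows by Fourier inversion as before.

Let $\mu(y)$ be the measure of $\{\psi\le y\}$. The function $\sqrt\psi$ is subadditive, and closed non-empty subsets of a torus satisfy $|X+X'|\ge\min(1,|X|+|X'|)$ by \cite{Mac}. Hence $\mu(y/K^2)\le\mu(y)/K$ whenever $\mu(y)<1$. If $\mu(y)=1$, then $y\ge\int\psi=s$. In both cases,
\[
\mu(y/K^2)\le\frac{\mu(y)}K+\Big(1-\frac1K\Big)\mathbf 1_{y\ge s}.
\]
Integrate this against $\tau'e^{-\tau'y}dy$ with $\tau'=\tau/K^2$.
\end{proof}

Put $K:=16$, $\tau_1:=1/(4K^2)$ and $\tau_2:=\tau_1/K^2$. Let $b_{ij}:=a_{ij}-a'_{ij}$, where $A'$ is an independent copy of $A$. Let $\mathsf R$ and $\mathsf C$ be independent random sets of rows and columns, containing each index independently with probability $1/K$. Define $\tilde A$ by
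\[
\tilde a_{ij}:=\begin{cases}b_{ij}\,\xi_{ij}^{\tau_2}&\text{if }(i,j)\in\mathsf R\times\mathsf C,\\ g_{ij}\chi_{ij}\mathbf 1_{b_{ij}\ne0}&\text{otherwise.}\end{cases}
\]
Here the $g_{ij}$ are standard Gaussian. The $\chi_{ij}$ are Bernoulli, with mean $1-e^{-\tau_1}$ if $i\notin\mathsf R$ and mean $1-e^{-\tau_2}$ otherwise. All these variables are independent given $\mathsf R$ and $\mathsf C$.

\begin{lem}\label{l:mix}
$\P(\det A=0)\le\P(\det\tilde A=0)$.
\end{lem}

\begin{proof}
As in Section \ref{sec:symproof}, condition on the pairs $(a_{ij},a'_{ij})$, so that the entries become $a'_{ij}+\epsilon_{ij}b_{ij}$. Fix all rows except the $i$-th, and let $v_j$ be the cofactors along that row. Put $x_j:=b_{ij}v_j$, and let $s$ be the number of non-zero $x_j$. By Lemma \ref{l:swap}, the determinant vanishes with probability at most
\[
K^{-1}\rho_{\tau_1}(x)+(1-K^{-1})e^{-\tau_1s}.
\]
This is exactly the probability that it vanishes after the following replacement: the row becomes $(b_{ij}\xi^{\tau_1}_{ij})_j$ if $i\in\mathsf R$, and $(g_{ij}\chi_{ij}\mathbf 1_{b_{ij}\ne0})_j$ if $i\notin\mathsf R$. Make this replacement in every row, one at a time.

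Now condition on $\mathsf R$ and on all columns except the $j$-th. Almost surely, the determinant vanishes exactly when two independent events occur. First, no Gaussian entry of the column has a non-zero cofactor. Second, the entries in the rows of $\mathsf R$ contribute zero. Applying Lemma \ref{l:swap} to the second event shows that we may replace these entries by those of $\tilde A$. Doing so in every column yields $\tilde A$.
\end{proof}

The next lemma is the Frobenius--K\"onig theorem of Hartfiel and Loewy \cite{HL}. We include its proof.

\begin{lem}\label{l:HL}
Almost surely, if $\tilde A$ is singular, then there are sets $I,J$ such that $\rank\tilde A[I,J]<|I|+|J|-n$ and $\tilde A[I,J]$ vanishes outside $\mathsf R\times\mathsf C$.
\end{lem}

\begin{proof}
Almost surely, every submatrix has the largest rank that it can attain as the $g_{ij}$ vary. Among the pairs $(I,J)$ satisfying the rank inequality, choose one with $|I|+|J|$ minimal. By minimality, every row of $\tilde A[I,J]$ lies in the span of its other rows, and the same holds for columns. So changing any single entry increases the rank. Hence no entry of this submatrix is a non-zero Gaussian one.
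\end{proof}

We also need a tail bound in the Kahn--Kalai theorem. The proof is the minimal fragment argument of Park and Pham \cite{PP}, with non-uniform weights as in \cite{PV} and with extra rounds as in \cite{Bell}.

Let $E$ be a finite set with weights $u_e\ge0$, and write $u^S:=\prod_{e\in S}u_e$. The \emph{cost} of a family $\mathcal H$ of subsets of $E$ is the minimum of $\sum_{S\in\mathcal G}u^S$ over all families $\mathcal G$ such that every member of $\mathcal H$ contains a member of $\mathcal G$.

\begin{lem}\label{l:frag}
Let $\mathcal H$ consist of sets of size at most $n$ and have cost at least $1/2$. Let $L:=2^{16}$, and let $m\ge2\log_2n$ be an integer. Suppose that $U$ contains each $e\in E$ independently with probability at least $1-e^{-Lmu_e}$. Then, for every integer $k\ge1$,
\[
\P\big(|S\setminus U|\ge k\text{ for all }S\in\mathcal H\big)\le2^{-km}.
\]
\end{lem}

\begin{proof}
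We may assume that $U$ is the union of $m$ independent sets, each containing $e$ with probability $1-e^{-Lu_e}$. We use one of them in each round.

Suppose that the current family has sets of size at most $\ell$, and let $U'$ be the set used in this round. For a member $S$, let its \emph{fragment} be a smallest set of the form $S'\setminus U'$, where $S'\subset S\cup U'$ is a member. A fragment $T$ of $S$ is contained in $S$. By minimality, it is also contained in every member that lies in $U'\cup T$. So, given $U'\cup T$, there are at most $\binom\ell r$ possible fragments $T$ of size $r$.

The law of $U'$ gives the outcome $U'\cup T$ at least $L^{|T|}u^T$ times the probability of the outcome $U'$. Hence the expected sum of $u^T$ over the distinct fragments of size greater than $\ell/2$ is at most $2^\ell L^{-\ell/2}=2^{-7\ell}$.

Call the round successful if this sum is at most $8^{-\ell}$. In that case, replace the family by its fragments of size at most $\ell/2$, and replace $\ell$ by $\lfloor\ell/2\rfloor$. Otherwise change nothing. The total loss of cost is at most $\sum_{\ell\ge1}8^{-\ell}<1/2$, so the family never becomes empty. Once $\ell<k$, some original member has fewer than $k$ elements outside $U$.

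If $\ell\ge k$ after all $m$ rounds, then at least $m/2$ rounds have failed. By Markov's inequality, each of them fails with conditional probability at most $16^{-k}$. So this has probability at most $2^m16^{-km/2}\le2^{-km}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
The matrix $x_{ij}:=\nu(\sigma(i)=j)$ is doubly stochastic, with entries at most $1/d$. By Chernoff's bound, with probability at least $1-2ne^{-d/48}$,
\begin{equation}\label{eq:typ}
\sum_{j\in\mathsf C}x_{ij}\le\frac18\ \text{ for all }i,\qquad\sum_{i\in\mathsf R}x_{ij}\le\frac18\ \text{ for all }j.
\end{equation}
Condition on such $\mathsf R$ and $\mathsf C$. The entries of $\tilde A$ are then independent. Since $\P(b_{ij}\ne0)\ge p_{ij}$, they satisfy $\P(\tilde a_{ij}\ne z)\ge\gamma p_{ij}$ for all $z$, where $\gamma:=\tau_2/6$.

Let $Q$ agree with $\tilde A$ on $\mathsf R\times\mathsf C$ and vanish elsewhere. Fix $r\ge0$ and sets $I_1\subset\mathsf R$, $J_1\subset\mathsf C$ of size $r$. Put
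\[
F:=(I_1\times\mathsf C)\cup(\mathsf R\times J_1).
\]
Condition on the entries in $F$, and suppose that $Q[I_1,J_1]$ is invertible. Define
\[
z_{ij}:=Q[i,J_1]\,Q[I_1,J_1]^{-1}\,Q[I_1,j],\qquad U:=\{(i,j)\notin F:\tilde a_{ij}\ne z_{ij}\},
\]
with $z_{ij}:=0$ if $r=0$. The numbers $z_{ij}$ depend only on the entries in $F$. So $U$ contains each $(i,j)\notin F$ independently with probability at least $\gamma p_{ij}$.

By \eqref{eq:typ}, the $\nu$-expectation of $|\sigma\cap F|$ is at most $r/4$. Hence $\nu(|\sigma\cap F|\le r/2)\ge1/2$. By \eqref{eq:spread}, the family
\[
\{\sigma\setminus F:\ |\sigma\cap F|\le r/2\}
\]
has cost at least $1/2$ for the weights $u_{ij}=p_{ij}/d$. Apply Lemma \ref{l:frag} with $m:=\lfloor\gamma d/L\rfloor$ and $k:=\lceil r/2\rceil+1$. It gives
\begin{equation}\label{eq:pivot}
\P\big(|\sigma\setminus U|\ge r+1\text{ for all permutations }\sigma\big)\le2^{-m(r/2+1)}.
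\end{equation}

Suppose now that $\tilde A$ is singular, and take $I,J$ from Lemma \ref{l:HL}. Let $r$ be the rank of $\tilde A[I,J]=Q[I,J]$, and let $I_1\times J_1$ be an invertible $r\times r$ submatrix of it. For this choice, $\tilde a_{ij}=z_{ij}$ on $I\times J$, so $U$ is disjoint from $I\times J$. Every permutation has at least $|I|+|J|-n\ge r+1$ elements in $I\times J$. Thus the event in \eqref{eq:pivot} occurs.

There are at most $n^{2r}$ choices of $(I_1,J_1)$. By Lemma \ref{l:mix},
\[
\P(\det A=0)\le2ne^{-d/48}+\sum_{r\ge0}n^{2r}2^{-m(r/2+1)}\le e^{-cd},
\]
provided $C$ is large and $c$ is small.
\end{proof}

\end{document}
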